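# Higher equations of motion at all levels and the poles of the Poisson operator in Liouville CFT

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baverez and Wu proved that the Poisson operator of Liouville theory has no poles on the chiral Fock space, so that the degenerate Virasoro modules of the theory are irreducible. We determine all poles of this operator on the full Fock space, with their exact orders, for every $\gamma\in(0,2)$. The main step is a proof of Zamolodchikov's higher equations of motion for all Kac labels $(r,s)$ and all $\gamma\in(0,2)$. These equations had been proved only for $rs\le2$.

## 1. Introduction

Let $\gamma\in(0,2)$ and $\mu>0$. Put
$$b=\frac\gamma2,\qquad Q=b+\frac1b,\qquad l(z)=\frac{\Gamma(z)}{\Gamma(1-z)},\qquad \hat\mu=\pi\mu\, l(b^2),\qquad h(x)=\frac{Q^2-x^2}4 .$$
For integers $j,k$ put $x_{j,k}=jb+k/b$, $\alpha_{j,k}=Q-x_{j,k}$ and $h_{j,k}=h(x_{j,k})$. The letters $r,s$ denote positive integers, and the *Kac table* is $\{\alpha_{r,s}\}$. Note that $h_{-r,s}=h_{r,s}+rs$.

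Let $\mathfrak U=\bigoplus_N\mathfrak U_N$ be the algebra generated by the negative Virasoro modes. It has the basis $L_{-\nu}=L_{-\nu_k}\cdots L_{-\nu_1}$ indexed by partitions. We identify it with the Verma module of central charge $1+6Q^2$ and weight $h$, whose Shapovalov form is $F_h$. The singular vector at $h=h_{r,s}$ is $S_{r,s}=L_{-1}^{rs}+\dots\in\mathfrak U_{rs}$.

Probabilistic Liouville theory has an entire family of primary states $\Psi_\alpha$ of weight $\Delta_\alpha=h(Q-\alpha)$. Two commuting Virasoro algebras $\mathbf L_n,\tilde{\mathbf L}_n$ act on them [GKRV, BGKRV]. For $u\in\mathfrak U$ we write $\mathbf u,\tilde{\mathbf u}$ for the corresponding operators. The Poisson operator $\mathcal P_\alpha$ sends free-field descendants to Liouville descendants. It is defined on the Fock space $\bigoplus\mathcal F_{N,\tilde N}$, graded by the two levels, and it is meromorphic in $\alpha$. Section 2 recalls the details.

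### Previous results

Baverez and Wu [BW1, Theorems 1.1 and 1.2] proved that $\mathcal P_\alpha$ has no poles on the chiral subspaces $\mathcal F_{N,0}$, and hence that $\mathbf S_{r,s}\Psi_{\alpha_{r,s}}=0$. Wu and Xu [WX] deduced BPZ equations of all orders on the sphere.

Beyond the chiral sector, Zamolodchikov [Z2] predicted the *higher equations of motion*
$$\partial_\alpha\big[\mathbf S_{r,s}\tilde{\mathbf S}_{r,s}\Psi_\alpha\big]_{\alpha=\alpha_{r,s}}=B_{r,s}\,\Psi_{\alpha_{-r,s}},\tag{1.1}$$
$$B_{r,s}=\hat\mu^{\,r}\,b^{1+2r-2s}\,l(s-rb^2)\,\Pi,\qquad \Pi=\prod_{\substack{|j|<r,\ |k|<s\\ (j,k)\ne(0,0)}}x_{j,k}.$$

The best rigorous result I know is [BW2, Theorem 1.1]. It proves (1.1) for $(r,s)=(1,2)$, and for $(2,1)$ when $\gamma<\sqrt2$. The case $\gamma=\sqrt2$ and the case of general $(r,s)$ are Open questions 1 and 2 there. Related low-level results for correlation functions are in [AR] and, for the boundary theory, in [C].

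### New results

Normalise the primary state by
$$K(h(x))=\mathcal N(x)\,\Psi_{Q-x},\qquad \mathcal N(x)=\hat\mu^{-x/2b}\,x\,\Gamma(bx)\,\Gamma(x/b).$$
Proposition 3.1 shows that $K$ is an entire, nowhere vanishing function of $h$. Put
$$R_{r,s}=2\prod_{\substack{1-r\le j\le r,\ 1-s\le k\le s\\ (j,k)\neq(0,0),(r,s)}}x_{j,k}.$$

**Theorem A.** *For all $\gamma\in(0,2)$ and all $r,s\geq1$, we have $\mathbf S_{r,s}K(h_{r,s})=\tilde{\mathbf S}_{r,s}K(h_{r,s})=0$ and*
$$\partial_h\big[\mathbf S_{r,s}\tilde{\mathbf S}_{r,s}K(h)\big]_{h=h_{r,s}}=R_{r,s}\,K(h_{r,s}+rs).\tag{1.2}$$
*Equation (1.1) holds whenever $l(s-rb^2)$ is finite.*

Equation (1.2) also covers the parameters where $B_{r,s}$ is infinite. For example, at $\gamma=\sqrt2$ it shows that the left side of (1.1) for $(2,1)$ equals $\frac14(\pi\mu)^2\,\partial_\alpha\Psi_\alpha|_{\alpha=Q}$.

To describe the Poisson operator, define
$$\mathsf G_N(h)=\sum_{|\nu|=|\nu'|=N}F_h^{-1}(\nu,\nu')\,L_{-\nu}\otimes L_{-\nu'},$$
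$$\mathsf P_{N,\tilde N}(h)=\sum_{\substack{|\nu|=|\nu'|=N\\|\tilde\nu|=|\tilde\nu'|=\tilde N}}F_h^{-1}(\nu,\nu')F_h^{-1}(\tilde\nu,\tilde\nu')\;\mathbf L_{-\nu}\tilde{\mathbf L}_{-\tilde\nu}K(h)\otimes L_{-\nu'}\otimes L_{-\tilde\nu'} .$$
By (6.2) below, $\mathsf P_{N,\tilde N}$ is the Poisson operator on $\mathcal F_{N,\tilde N}$, written in the basis dual to the Verma basis.

**Theorem B.** *Let $\gamma\in(0,2)$.*

1. *There are entire functions $\mathsf Z_{N,\tilde N}$, with $\mathsf Z_{0,0}=K$, such that*
$$\mathsf P_{N,\tilde N}(h)=\sum_{m=0}^{\min(N,\tilde N)}\mathsf Z_{N-m,\tilde N-m}(h+m)\,\mathsf G_m(h).\tag{1.3}$$
*The products are taken in $\mathfrak U\otimes\mathfrak U$.*
2. *The operator $\mathcal P_\alpha|_{\mathcal F_{N,\tilde N}}$ is holomorphic off the Kac table. At a point $\alpha_0$ of the Kac table, the order of its pole equals the order of the pole at $h=\Delta_{\alpha_0}$ of the inverse Shapovalov matrix of level $\min(N,\tilde N)$. In particular, its poles are exactly the $\alpha_{r,s}$ with $rs\le\min(N,\tilde N)$.*
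3. *If $\gamma^2\notin\mathbb Q$, these poles are simple, and*
$$\operatorname*{Res}_{h=h_{r,s}}\mathsf P_{N,\tilde N}=R_{r,s}^{-1}\;\mathsf P_{N-rs,\tilde N-rs}(h_{r,s}+rs)\,(S_{r,s}\otimes S_{r,s}).\tag{1.4}$$

The main theorem of [BW1] is the case $\tilde N=0$. Our proofs do not use it.

Poles of higher order do occur. For $\gamma=\sqrt2$ we have $h_{4,1}=h_{2,2}$. The level-4 Kac determinant has a double zero there, while the kernel is spanned by a single singular vector. So $\mathcal P_\alpha$ has a double pole on $\mathcal F_{4,4}$.

**A disagreement with [BW2].** Theorem 1.1(2) of [BW2] asserts that the left side of (1.1) for $(2,1)$ vanishes when $\gamma>\sqrt2$. Theorem A contradicts this, since $R_{2,1}=4(b^4-1)\neq0$ and $K$ never vanishes. In that regime the right side arises in our proof from an operator product term of momentum $\alpha_1+\alpha_2+4/\gamma$, rather than $\alpha_1+\alpha_2+2\gamma$. In the other cases of that theorem, our constants agree with theirs.

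### Method

We continue the spectral expansion of the state created by $V_{\alpha_1}(0)V_{\alpha_2}(z)$ to $\alpha_1+\alpha_2=\alpha_{r,s}$. This produces the "discrete terms" of [ZZ]. The state is holomorphic in $\alpha_1+\alpha_2$, so the poles of these terms must cancel, and the cancellation is (1.1). Such cancellations are familiar in the physics bootstrap, and the final computation with the DOZZ formula parallels [Z2].

The analytic difficulty is that we have no bounds on the full sum over descendants after continuation. We therefore continue a truncated expansion and control the remainder by the two-constants theorem. As in [BW1], we treat generic $\gamma$ first and then use continuity in $\gamma$.

## 2. Results used

### 2.1 Operators ([GKRV, §§4–5], [BGKRV, Theorem 1.1])

Let $\varphi$ be the log-correlated Gaussian field on the circle, with law $\mathbb P$ and harmonic extension $P\varphi$. Let $X=P\varphi+X_{\mathbb D}$, where $X_{\mathbb D}$ is an independent Dirichlet free field with covariance $G_{\mathbb D}\geq0$. Then $X$ has covariance $-\log|w-w'|$ in the unit disc $\mathbb D$.

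Its chaos $M_\gamma$ is normalised by $\mathbb E M_\gamma(dw)=dw$, and $M_\gamma(\mathbb D)$ has all negative moments. The map $(\gamma,g)\mapsto\int g\,dM_\gamma$ is continuous in probability on $(0,2)\times L^1(\mathbb D)$. This follows from [JSW] for smooth compactly supported $g$, and then in general from the first moment.

Let $\mathcal H=L^2(dc\otimes\mathbb P)$, with inner product linear in the first argument. The Hamiltonian $\mathbf H=\mathbf L_0+\tilde{\mathbf L}_0$ has the quadratic form
$$\mathcal E(u)=\tfrac12\|\partial_cu\|^2+\tfrac{Q^2}2\|u\|^2+\|\mathbf P^{1/2}u\|^2+\mu V_0(u,u).$$
Here $\mathbf P$ equals $N+\tilde N$ on $\mathcal F_{N,\tilde N}$, and
$$V_n(u,u')=\int dc\,e^{\gamma c}\int_0^{2\pi}e^{in\theta}\,\mathbb E\big[(u\overline{u'})(c,\varphi-\gamma\log|e^{i\theta}-\cdot|)\big]d\theta .$$
Let $\mathcal D$ be the form domain and $\mathcal D'$ its dual. Put $c_-=\min(c,0)$, $\mathcal D_\beta=e^{-\beta c_-}\mathcal D$ and $\mathcal D'_\beta=e^{-\beta c_-}\mathcal D'$.

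In terms of the Heisenberg modes $\mathbf A_n$, for $n\ne0$,
$$\mathbf L_n=\sum_{m\neq0,n}\mathbf A_{n-m}\mathbf A_m+i(\partial_c-nQ)\mathbf A_n+\tfrac\mu2V_n,$$
and similarly for $\tilde{\mathbf L}_n$. The first term does not depend on $\gamma$ and is form-bounded by $1+\mathbf P$. Also $\|\mathbf A_nu\|\le C_n\|(1+\mathbf P)^{1/2}u\|$ and $|V_n(u,u')|^2\le V_0(u,u)V_0(u',u')$. Hence
$$\mathbf L_n,\tilde{\mathbf L}_n:\mathcal D_\beta\to\mathcal D'_\beta\quad\text{are bounded, locally uniformly in }\gamma.\tag{2.1}$$

A family of states is called holomorphic if it is locally holomorphic in some $\mathcal D_\beta$. A *test function* is a bounded measurable $f(c,\varphi)$ with compact support in $c$. Test functions separate the points of each $\mathcal D_\beta$.

### 2.2 Eigenstates ([GKRV, §6], [BGKRV, Theorem 1.2 and §4])

The states $\Psi_{\alpha,\nu,\tilde\nu}=\mathbf L_{-\nu}\tilde{\mathbf L}_{-\tilde\nu}\Psi_\alpha$ are entire in $\alpha$, with values in $\mathcal D_\beta$ for $\beta>|\operatorname{Re}\alpha-Q|$. They span a highest-weight module of weights $(\Delta_\alpha,\Delta_\alpha)$ for the two commuting Virasoro algebras. These relations hold for generic $\alpha$, hence for all $\alpha$ by continuity. The reflection formula says that
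$$\mathcal N(x)\Psi_{Q-x}\ \text{ is even in }x.\tag{2.2}$$
Let $\zeta(c)$ be smooth, equal to $1$ for $c\leq-1$ and to $0$ for $c\geq0$. By construction, for real $x>0$,
$$\Psi_{Q-x}-\zeta e^{-xc}\in\mathcal D_\beta\quad\text{for some }\beta<x.\tag{2.3}$$

### 2.3 The Poisson operator ([GKRV, §§4, 5, 7], [BGKRV, §3], [Fr])

The free-field descendants $q_{\alpha,\nu,\tilde\nu}\in\mathcal F_{|\nu|,|\tilde\nu|}$ are polynomials in the modes of $\varphi$, with coefficients polynomial in $\alpha$ and $Q$. They form a basis of the Fock space when $\alpha$ is not in the Kac table, and
$$\langle q_{\alpha,\nu,\tilde\nu},q_{2Q-\bar\alpha,\nu',\tilde\nu'}\rangle_{L^2(\mathbb P)}=F_{\Delta_\alpha}(\nu,\nu')F_{\Delta_\alpha}(\tilde\nu,\tilde\nu').\tag{2.4}$$
The Poisson operator is given by $\mathcal P_\alpha q_{\alpha,\nu,\tilde\nu}=\Psi_{\alpha,\nu,\tilde\nu}$. For sufficiently negative $\alpha$,
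$$\Psi_{\alpha,\nu,\tilde\nu}=\lim_{t\to\infty}e^{t(2\Delta_\alpha+|\nu|+|\tilde\nu|)}e^{-t\mathbf H}\big(e^{(\alpha-Q)c}q_{\alpha,\nu,\tilde\nu}\big)\tag{2.5}$$
in a weighted space. Write $X(e^{-t+i\theta})=B_t+\varphi_t(\theta)$, where $B$ is a Brownian motion and $(\varphi_t)$ is an independent stationary process with generator $-\mathbf P$. Then
$$e^{-t\mathbf H}u=e^{-Q^2t/2}\,\mathbb E_\varphi\Big[u(c+B_t,\varphi_t)\exp\Big(-\mu e^{\gamma c}\int_{e^{-t}<|w|<1}|w|^{-\gamma Q}dM_\gamma\Big)\Big],\tag{2.6}$$
where $\mathbb E_\varphi$ is conditional expectation given $\varphi$.

### 2.4 Plancherel, Ward and DOZZ formulas ([GKRV, §§3, 6–8], [KRV])

For $u,f\in\mathcal H$,
$$\langle u,f\rangle=\frac1{2\pi}\sum_{\nu,\nu',\tilde\nu,\tilde\nu'}\int_0^\infty\langle u,\Psi_{Q+iP,\nu,\tilde\nu}\rangle\langle\Psi_{Q+iP,\nu',\tilde\nu'},f\rangle F^{-1}_{h(iP)}(\nu,\nu')F^{-1}_{h(iP)}(\tilde\nu,\tilde\nu')\,dP,\tag{2.7}$$
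and the matrices $F_{h(iP)}$ are positive definite.

Let $\Upsilon=\Upsilon_b$ be the usual entire function. It satisfies
$$\Upsilon(Q-z)=\Upsilon(z),\quad \Upsilon(z+b)=l(bz)b^{1-2bz}\Upsilon(z),\quad\Upsilon(z+1/b)=l(z/b)b^{2z/b-1}\Upsilon(z).\tag{2.8}$$
Its zero set is $(-\Lambda)\cup(Q+\Lambda)$, where $\Lambda=\{x_{j,k}:j,k\ge0\}$. The zeros are simple if $b^2\notin\mathbb Q$. Put $\kappa=\hat\mu\, b^{2-2b^2}$. By (2.8), formula (2.2) is equivalent to
$$\kappa^{-x/2b}\,\Upsilon(-x)\,\Psi_{Q-x}\ \text{ is even in }x.\tag{2.9}$$

From now on write
$$\alpha_1=\tfrac12(Q-\sigma+\lambda),\qquad\alpha_2=\tfrac12(Q-\sigma-\lambda).$$
The DOZZ constant $C^{\rm DOZZ}(\alpha_1,\alpha_2,Q+x)$ is
$$\mathcal C(x,\sigma)=\frac{\kappa^{(\sigma-x)/2b}\;\Upsilon'(0)\Upsilon(\alpha_1)\Upsilon(\alpha_2)\Upsilon(-x)}{\Upsilon(\frac{x-\sigma}2)\Upsilon(\frac{-x-\sigma}2)\Upsilon(\frac{Q+x-\lambda}2)\Upsilon(\frac{Q+x+\lambda}2)}.$$
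For real $\alpha_1,\alpha_2<Q$ and $z\in(0,1)$, the state created by $V_{\alpha_1}(0)V_{\alpha_2}(z)$ is
$$U_\sigma(z)=e^{-\sigma c}z^{-\alpha_1\alpha_2}(1-z^2)^{\alpha_2^2/2}e^{\alpha_2P\varphi(z)}\,\mathbb E_\varphi\exp\Big(-\mu e^{\gamma c}\!\int_{\mathbb D}e^{\gamma\alpha_1G_{\mathbb D}(\cdot,0)+\gamma\alpha_2G_{\mathbb D}(\cdot,z)}dM_\gamma\Big).\tag{2.10}$$
If moreover $\sigma<0$ and $x=-iP$ with $P>0$, then
$$z^{2\Delta_{\alpha_1}+2\Delta_{\alpha_2}}\langle U_\sigma(z),\Psi_{Q-x,\nu,\tilde\nu}\rangle=\tfrac12\,\mathcal C(x,\sigma)\,v(L_{-\nu})\,v(L_{-\tilde\nu})\,z^{2h(x)+|\nu|+|\tilde\nu|}.\tag{2.11}$$
Here $v$ is the linear form on $\mathfrak U$ given by
$$v(L_{-\nu})=\prod_j\Big(\nu_j\Delta_{\alpha_2}-\Delta_{\alpha_1}+h(x)+\sum_{i<j}\nu_i\Big).$$

When $\alpha_1,\alpha_2\geq0$, the integral in (2.10) is at least $M_\gamma(\mathbb D)$. The negative moments then give
$$e^{-\beta c_-}U_\sigma(z)\in\mathcal H\quad\text{for }0\le\beta<-\sigma,\ \text{ with norm locally bounded in }\sigma.\tag{2.12}$$

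### 2.5 Verma modules

The Kac determinant of level $N$ is a nonzero multiple of $\prod_{rs\le N}(h-h_{r,s})^{\dim\mathfrak U_{N-rs}}$. A singular vector of a given level is unique up to a scalar, and the coefficients of $S_{r,s}$ are Laurent polynomials in $b$; see [FF, Y]. Yanagida [Y] proved that
$$\partial_hF_h(S_{r,s},S_{r,s})\big|_{h=h_{r,s}}=R_{r,s}.\tag{2.13}$$
The Feigin–Fuchs projection formula [FF, Ke] states that at $x=x_{r,s}$,
$$v(S_{r,s})^2=\prod_{\substack{j=1-r,3-r,\dots,r-1\\k=1-s,3-s,\dots,s-1}}\Big(\frac{Q+\sigma+x_{j,k}}2\Big)^2\Big(\frac{\lambda+x_{j,k}}2\Big)^2.\tag{2.14}$$

The next lemma is the mechanism behind Zamolodchikov's recursion [Z1]. We include its short proof.

**Lemma 2.1.** *If $b^2\notin\mathbb Q$, the poles of $\mathsf G_N$ are the $h_{r,s}$ with $rs\leq N$. They are simple, and*
$$\operatorname*{Res}_{h=h_{r,s}}\mathsf G_N=R_{r,s}^{-1}\,\mathsf G_{N-rs}(h_{r,s}+rs)\,(S_{r,s}\otimes S_{r,s}).$$

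*Proof.* Write $S=S_{r,s}$, $\epsilon=h-h_{r,s}$ and $h'=h_{r,s}+rs$. Since $b^2$ is irrational, the Kac weights are distinct, $h'$ is not one of them, and $R_{r,s}\ne0$.

The kernel of $F_{h_{r,s}}$ on $\mathfrak U_N$ contains $\mathfrak U_{N-rs}S$. The Kac determinant vanishes only to order $\dim\mathfrak U_{N-rs}$, so this is the whole kernel.

For $u,u'\in\mathfrak U_{N-rs}$, write $u^*u'$ in normal order. It is the polynomial $F_{L_0}(u,u')$ in $L_0$, plus terms that begin with a negative mode and end with a positive mode. Positive modes send $S$ to $O(\epsilon)$. So (2.13) gives
$$F_h(uS,u'S)=\epsilon R_{r,s}F_{h'}(u,u')+O(\epsilon^2).$$
With respect to the kernel and a complement, the off-diagonal blocks of $F_h$ are $O(\epsilon)$, and the complementary block is invertible at $\epsilon=0$. Block inversion gives the result. ∎

## 3. The normalised state and continuity in $\gamma$

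**Proposition 3.1.**

(a) *$K$ is entire and vanishes nowhere.*

(b) *For each test function $f$ and all $\nu,\tilde\nu$, the function $(\gamma,h)\mapsto\langle\mathbf L_{-\nu}\tilde{\mathbf L}_{-\tilde\nu}K(h),f\rangle$ is continuous on $(0,2)\times\mathbb C$.*

*Proof.* Write $K_x=\mathcal N(x)\Psi_{Q-x}$. On $\operatorname{Re}x\ge0$, the function $\mathcal N$ has no zeros, and its only singularity is a simple pole at $0$. An even function cannot have a simple pole at $0$. So by (2.2), $K_x$ is even and entire, and hence entire in $h(x)$.

All constants below are locally uniform in $\gamma$.

*Step 1: a resolvent bound.* Let $\beta\geq0$, $u\in\mathcal D_\beta$ and $w=e^{\beta c_-}u$. Expanding the derivative term of the form gives
$$\langle e^{\beta c_-}\mathbf Hu,w\rangle=\mathcal E(w)-\tfrac{\beta^2}2\|1_{c<0}w\|^2+i\beta\operatorname{Im}\langle\partial_cw,1_{c<0}w\rangle.\tag{3.1}$$
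Let $x=a+iy$ with $a>\beta$. Let $\mathcal E_1\ge0$ be the sum of the last two terms of $\mathcal E$. Using $2|y|\,\|\partial_cw\|\|w\|\le\|\partial_cw\|^2+y^2\|w\|^2$, we obtain
$$\begin{aligned}\operatorname{Re}\Big(\bar x\,\langle e^{\beta c_-}(\mathbf H-2h(x))u,w\rangle\Big)&\ge a\,\mathcal E_1(w)+\tfrac{a-\beta}2\|\partial_cw\|^2+\tfrac{a(a^2-\beta^2)}2\|w\|^2\\&\ge(a-\beta)\min(1,a^2/Q^2)\,\mathcal E(w).\end{aligned}$$
By the Lax–Milgram theorem, $\mathbf H-2h(x):\mathcal D_\beta\to\mathcal D'_\beta$ is invertible. Its inverse has norm at most $|x|(a-\beta)^{-1}\max(1,Q^2/a^2)$.

Put $e_x=(\mathbf H-2h(x))(\zeta e^{-xc})$. It is the sum of a smooth compactly supported function of $c$ and the potential term. By Cauchy–Schwarz for $V_0$, the squared $\mathcal D'_\beta$-norm of the potential term is at most $C\int_{-\infty}^0e^{2(b+\beta-a)c}dc$. We claim that
$$\Psi_{Q-x}=\zeta e^{-xc}-(\mathbf H-2h(x))^{-1}e_x\qquad\text{for }\beta<\operatorname{Re}x<\beta+b.\tag{3.2}$$
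For real $x$, the difference of the two sides lies in some $\mathcal D_{\beta'}$ with $\beta'<x$, by (2.3). It is annihilated by $\mathbf H-2h(x)$, so it is zero. Both sides are holomorphic in the strip, which proves (3.2).

*Step 2: non-vanishing.* If $\operatorname{Re}x>0$, then (3.2) shows $\Psi_{Q-x}\ne0$, because $\zeta e^{-xc}\notin\mathcal D_\beta$.

For $x=-iP$, use (2.11) with $\lambda=0$ and $\sigma\in(-Q,0)$. On the imaginary axis, $\mathcal C(\cdot,\sigma)$ has no pole, and its only zero is a simple zero at $0$. So $|\langle U_\sigma(z),K_{-iP}\rangle|$ is nonzero for $P>0$ and has a nonzero limit as $P\to0$. By (2.12), this limit is $|\langle U_\sigma(z),K_0\rangle|$. Together with evenness, this proves (a).

*Step 3: uniform bounds.* Fix $\varrho>0$ and put $\beta_0=\varrho+1$. Apply (3.2) with $\beta=\max(0,a-b/2)$, and use evenness. This gives
$$\|e^{\beta_0c_-}K_x\|\le C|\operatorname{Re}x|^{-4}\qquad(|x|\le\varrho).$$
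On the circle $|x|=\varrho$ we have $|x^2+\varrho^2|=2\varrho|\operatorname{Re}x|$. The maximum principle applied to $(x^2+\varrho^2)^4K_x$ therefore gives $\|e^{\beta_0c_-}K_x\|\le C$ for $|x|\le\varrho/2$.

Let $u\in\mathcal D_{\beta_0}$ be an eigenvector of $\mathbf H$ with eigenvalue in a bounded set. The real part of (3.1) gives
$$\|u\|^2_{\mathcal D_{\beta_0}}\le C\|e^{\beta_0c_-}u\|^2\le C\|u\|_{\mathcal D_{\beta_0}}\|u\|_{\mathcal D'_{\beta_0}}.$$
Every descendant of $K_x$ is such an eigenvector. By (2.1) and induction on the number of modes, each $\mathbf L_{-\nu}\tilde{\mathbf L}_{-\tilde\nu}K_x$ is bounded in $\mathcal D_{\beta_0}$ for $|x|\le\varrho/2$, locally uniformly in $\gamma$.

*Step 4: continuity for large real $x$.* Let $n=|\nu|+|\tilde\nu|$. Let $\phi_t(\gamma,x)$ be the pairing with $f$ of the expression under the limit in (2.5), where $\alpha=Q-x$. By (2.6),
$$\phi_t=\int dc\,e^{-xc}\,\mathbb E\Big[Y_t\exp\Big(-\mu e^{\gamma c}\int_{e^{-t}<|w|<1}|w|^{-\gamma Q}dM_\gamma\Big)\bar f\,\Big],$$
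where $Y_t=e^{-xB_t-x^2t/2}e^{nt}q_{Q-x,\nu,\tilde\nu}(\varphi_t)$ is a martingale. The function $\phi_t$ is entire in $x$, and it is continuous in $\gamma$ by dominated convergence.

Let $x=a+iy$ with $a>Q+2n/\gamma$ and $|y|<1$. By the martingale property, we may replace $Y_k$ by $Y_{k+1}$ in $\phi_k$. Apply Girsanov's theorem to $B$, then Cauchy–Schwarz and the inequality $\min(1,Z)^2\le Z$. Locally uniformly in $(\gamma,x)$, this gives
$$|\phi_{k+1}-\phi_k|\le Ce^{k(n+y^2/2)}\Big(\int_{e^{-k-1}<|w|<e^{-k}}|w|^{\gamma(a-Q)}dw\Big)^{1/2}\le Ce^{-k/2}.$$
So $\lim_k\phi_k$ is holomorphic in this half-strip and continuous in $\gamma$. By (2.5) and the identity theorem, it equals $\langle\Psi_{Q-x,\nu,\tilde\nu},f\rangle$.

Now let $\gamma_j\to\gamma$. The corresponding entire functions $x\mapsto\langle\mathbf L_{-\nu}\tilde{\mathbf L}_{-\tilde\nu}K_x,f\rangle$ are locally uniformly bounded by Step 3. By Step 4, they converge for large real $x$ to the function with parameter $\gamma$. Vitali's theorem gives locally uniform convergence on $\mathbb C$, which proves (b). ∎

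## 4. The operator product expansion with discrete terms

In this section $b^2\notin\mathbb Q$. Put $\delta=\frac14(b^{-1}-b)$. Fix $\lambda\in(-\delta,\delta)$, a number $\sigma_0>0$ and a test function $f$. Let
$$\Omega=\{\sigma\in\mathbb C:\ -\delta<\operatorname{Re}\sigma<\sigma_0+1,\ (\operatorname{Im}\sigma)^2<\gamma\delta\}.$$
On $\Omega$ we have $\operatorname{Re}\alpha_j<2/\gamma-\delta$ and $|\operatorname{Im}\sigma|<1$. For real $\sigma\in\Omega$ and $t\ge1$, put
$$G(\sigma,t)=e^{-2t(\Delta_{\alpha_1}+\Delta_{\alpha_2})}\langle U_\sigma(e^{-t}),f\rangle .$$

**Lemma 4.1.** *$G(\cdot,t)$ extends holomorphically to $\Omega$. There are constants $A,C$ such that $|G(\sigma,t)|\le Ce^{At}$ for all $\sigma\in\Omega$ and $t\geq1$.*

*Proof.* We use the martingale argument of [KRV]. Let $z_1=0$, $z_2=z=e^{-t}$ and $\epsilon_k=ze^{-k}/3$. Let $O_k$ be $\mathbb D$ with the two discs $B(z_j,\epsilon_k)$ removed. With circle averages $X_\epsilon$, put
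$$Y_k(\sigma)=\prod_{j=1}^2\epsilon_k^{\alpha_j^2/2}e^{\alpha_jX_{\epsilon_k}(z_j)},\qquad u_k(\sigma)=\int dc\,e^{-\sigma c}\,\mathbb E\big[Y_k(\sigma)e^{-\mu e^{\gamma c}M_\gamma(O_k)}\bar f\,\big].$$
Each $u_k$ is entire. For real $\sigma$, Girsanov's theorem identifies $u_k$ with the pairing of $f$ and (2.10), with the integral restricted to $O_k$. Thus $u_k\to\langle U_\sigma(z),f\rangle$.

By the Markov property, $Y_k$ is a martingale for the filtration generated by the field outside the discs. Also $|Y_k(\sigma)|=\epsilon_k^{-(\operatorname{Im}\sigma)^2/4}Y_k(\operatorname{Re}\sigma)$. With $a_j=\operatorname{Re}\alpha_j$, it follows that
$$\begin{aligned}|u_{k+1}-u_k|&\le C\,\mathbb E\big[|Y_{k+1}|\,M_\gamma(O_{k+1}\setminus O_k)\big]\\&\le C\epsilon_{k+1}^{-\gamma\delta/4}z^{-a_1a_2}\int_{O_{k+1}\setminus O_k}|w|^{-\gamma a_1}|w-z|^{-\gamma a_2}dw\le Cz^{-A'}e^{-3k\gamma\delta/4}.\end{aligned}$$
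The last step uses $2-\gamma a_j>\gamma\delta$. Likewise $|u_0|\le Cz^{-A'}$. Summing over $k$ proves the lemma. ∎

Put $w_N=(v\otimes\mathrm{id})\,\mathsf G_N(h(x))\in\mathfrak U_N$, which depends rationally on $(x,\sigma)$, and
$$W_{N,\tilde N}(x,\sigma)=\mathbf w_N\tilde{\mathbf w}_{\tilde N}\Psi_{Q-x}.$$
For $\omega\in\Lambda$, define
$$\mathcal C_\omega(\sigma)=\tfrac12\operatorname*{Res}_{x=\sigma-2\omega}\mathcal C(x,\sigma)=\kappa^{\omega/b}\,\frac{\Upsilon'(0)\,\Upsilon(2\omega-\sigma)}{\Upsilon'(-\omega)\,\Upsilon(\omega-\sigma)}\,\frac{\Upsilon(\alpha_1)\Upsilon(\alpha_2)}{\Upsilon(\alpha_1+\omega)\Upsilon(\alpha_2+\omega)},\tag{4.1}$$
$$D_{\omega,N,\tilde N}(\sigma)=\mathcal C_\omega(\sigma)\,W_{N,\tilde N}(\sigma-2\omega,\sigma).$$
These functions are meromorphic in $\sigma$, and $\mathcal C_0=1$.

**Proposition 4.2.** *Let $\eta>0$. For every sufficiently large integer $T$ and every sufficiently small circle centred at $\sigma_0$,*
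$$G(\sigma,t)=\sum_{\substack{\omega\in\Lambda\\2\omega<\sigma_0}}\ \sum_{N+\tilde N\le T}\langle D_{\omega,N,\tilde N}(\sigma),f\rangle\,e^{-t(2h(\sigma-2\omega)+N+\tilde N)}+O(e^{-2h(\eta)t})\tag{4.2}$$
*as $t\to\infty$, uniformly for $\sigma$ on the circle.*

*Proof.* Decreasing $\eta$ only strengthens the claim. So assume that $\eta<1$ and that distinct points of $2\Lambda\cap[0,\sigma_0+4]$ are more than $2\eta$ apart. For $T\ge2$, put
$$g(x,\sigma,t)=\mathcal C(x,\sigma)\sum_{N+\tilde N\le T}\langle W_{N,\tilde N}(x,\sigma),f\rangle\,e^{-t(2h(x)+N+\tilde N)}.$$
By (2.9), $g$ is even in $x$. Let $d_\omega(\sigma,t)=\frac12\operatorname{Res}_{x=\sigma-2\omega}g$, which is the inner sum in (4.2).

Consider $\sigma$ with $-Q<\operatorname{Re}\sigma<\sigma_0+2$ and $|\operatorname{Im}\sigma|<2$. The only poles of $g$ in the strip $|\operatorname{Re}x|\le1$ are then among the points $\pm(\sigma-2\omega)$, $\omega\in\Lambda$. Indeed, the other poles of $\mathcal C$ and the poles of $w_N$ have $|\operatorname{Re}x|\ge Q-\delta>1$. For $\operatorname{Re}\sigma\notin2\Lambda$, define
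$$J(\sigma,t)=\frac1{8\pi i}\int_{-iT}^{iT}g\,dx+\sum_{2\omega<\operatorname{Re}\sigma}d_\omega .\tag{4.3}$$

*Step 1: $J$ continues meromorphically.* Let $\Gamma_\eta$ be the polygonal path through $-iT,\ \eta-iT,\ \eta+iT,\ iT$. Suppose $0<|\operatorname{Re}\sigma-2\omega_1|<\eta/2$ with $\omega_1\in\Lambda$. Exactly one of the two points $\pm(\sigma-2\omega_1)$ lies between $\Gamma_\eta$ and the imaginary axis. By evenness, the residue there is $\pm2d_{\omega_1}$. In both cases the residue theorem gives
$$J(\sigma,t)=\frac1{8\pi i}\int_{\Gamma_\eta}g\,dx+\tfrac12d_{\omega_1}+\sum_{\omega<\omega_1}d_\omega .\tag{4.4}$$
This formula continues $J$ across the line $\operatorname{Re}\sigma=2\omega_1$.

The integrals in (4.3) and (4.4) are holomorphic in $\sigma$ and locally uniformly $O(e^{-2h(\eta)t})$. The poles of the $d_\omega$ come from finitely many meromorphic functions that do not depend on $t$. So there is a nonzero polynomial $p_T(\sigma)$ such that $p_TJ$ is holomorphic near $\overline\Omega$ for all $t$.

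For $\sigma\in\overline\Omega$, every exponential in these formulas is evaluated at a point with $|\operatorname{Re}x|\le\sigma_0+1$. Together with Lemma 4.1, this gives
$$|p_T\,(G-J)|\le C_Te^{At}\quad\text{on }\Omega,\qquad\text{with }A>0\text{ independent of }T.\tag{4.5}$$

*Step 2: the remainder on a real segment.* Let $\sigma\in I=[-\delta/2,-\delta/4]$. By (2.7), (2.11) and evenness, $J$ is the part of the Plancherel expansion of $G$ with $P\le T$ and $N+\tilde N\le T$.

On the remaining part, the energy $2h(iP)+N+\tilde N$ is at least $T$. By (2.11), the spectral coefficients at time $t$ are those at time $1$ multiplied by $e^{-(t-1)\cdot\text{energy}}$. Cauchy–Schwarz in (2.7), together with (2.12), gives
$$|G-J|\le Ce^{-T(t-1)}\|U_\sigma(e^{-1})\|\,\|f\|\le C_Te^{-Tt}\quad\text{on }I.\tag{4.6}$$

*Step 3: propagation of the bound.* Fix a closed disc in $\Omega\setminus I$ centred at $\sigma_0$. On this disc, the harmonic measure of $I$ in $\Omega\setminus I$ is at least some $\theta>0$, which does not depend on $T$. The two-constants theorem, applied with (4.5) and (4.6), gives
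$$|p_T\,(G-J)|\le C_Te^{-(\theta T-A)t}$$
on the disc. Take $T$ with $\theta T-A\ge Q^2/2$. Then $G-J=O(e^{-Q^2t/2})$ on every sufficiently small circle centred at $\sigma_0$.

If $\sigma_0\notin2\Lambda$, then (4.3) gives (4.2). If $\sigma_0=2\omega_1$, use (4.4) and note that $d_{\omega_1}=O(e^{-2h(\eta)t})$ on such a circle. ∎

## 5. Proof of Theorem A

Fix $r,s$. In Steps 1–4 we assume that $b$ is transcendental. Write
$$S=S_{r,s},\quad\sigma_0=x_{r,s},\quad\Theta=\tfrac12\sigma_0R_{r,s},\quad\omega_*=\min(rb,s/b),\quad y=\sigma_0-2\omega_*=|x_{-r,s}|>0.$$
Choose $\lambda\in(-\delta,\delta)$ so that $a=\frac12(Q-\sigma_0+\lambda)$ is not in $b\mathbb Z+b^{-1}\mathbb Z$. This $a$ is the value of $\alpha_1$ at $\sigma=\sigma_0$. Put
$$\varpi(z)=\prod_{0\le j<r,\ 0\le k<s}(z+x_{j,k}).$$
Let $p$ be the value of $v(S)$ at $x=\sigma=\sigma_0$. By (2.14),
$$p^2=\varpi(-\sigma_0)^2\,\varpi(a)^2\ne0.\tag{5.1}$$

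**Step 1: cancellation of poles.** Apply Proposition 4.2 with $\eta<y$ and $T\ge2rs$, and integrate (4.2) around the circle. The left side contributes zero, by Lemma 4.1.

The term $(\omega,N,\tilde N)$ contributes $2\pi i\,e^{-tE}$ times a polynomial in $t$, where
$$E=2h(\sigma_0-2\omega)+N+\tilde N.$$
The constant term of this polynomial is $\langle\operatorname{Res}_{\sigma_0}D_{\omega,N,\tilde N},f\rangle$.

The total is an exponential polynomial of size $O(e^{-2h(\eta)t})$. Its terms with $E<2h(\eta)$ must therefore vanish. Since $2h(\eta)>2h(y)=2h_{r,s}+2rs$ and $f$ is arbitrary, we get
$$\sum_{(\omega,N,\tilde N):\ E=2h_{r,s}+n}\ \operatorname*{Res}_{\sigma=\sigma_0}D_{\omega,N,\tilde N}=0\qquad(0\le n\le2rs).\tag{5.2}$$

To see which $\omega$ occur, write $\sigma_0-2\omega=x_{j,k}>0$. Then
$$2h_{j,k}-2h_{r,s}=\tfrac12(r^2-j^2)b^2+\tfrac12(s^2-k^2)b^{-2}+rs-jk.$$
Since $b$ is transcendental, this is an integer only if $|j|=r$ and $|k|=s$. That means $\omega\in\{0,\omega_*\}$. So the cases $n=rs$ and $n=2rs$ of (5.2) read
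$$\sum_{N+\tilde N=rs}\operatorname*{Res}_{\sigma_0}W_{N,\tilde N}(\sigma,\sigma)=0,\tag{5.3}$$
$$\sum_{N+\tilde N=2rs}\operatorname*{Res}_{\sigma_0}W_{N,\tilde N}(\sigma,\sigma)+\Big(\operatorname*{Res}_{\sigma_0}\mathcal C_{\omega_*}\Big)\Psi_{Q-y}=0.\tag{5.4}$$

**Step 2: the descendant terms.** Consider $w_N$ along the diagonal $x=\sigma$. By Lemma 2.1, it is regular at $\sigma_0$ if $N<rs$. Otherwise it has at most a simple pole, with residue in $\mathfrak US$. Since $h'(\sigma_0)=-\sigma_0/2$, the residue of $w_{rs}$ is $-(p/\Theta)S$.

Thus (5.3) says $(\mathbf S+\tilde{\mathbf S})\Psi_{\alpha_{r,s}}=0$. The two summands lie in different eigenspaces of $\mathbf L_0$, so
$$\mathbf S\Psi_{\alpha_{r,s}}=\tilde{\mathbf S}\Psi_{\alpha_{r,s}}=0.\tag{5.5}$$

In (5.4), split each $w_N$ into its polar and regular parts. By (5.5) and the commutativity of the two algebras, a term with only one polar part is regular. Two polar parts occur only for $N=\tilde N=rs$. As $\partial_\sigma=-\partial_\alpha$, we obtain
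$$\frac{p^2}{\Theta^2}\,\partial_\alpha\big[\mathbf S\tilde{\mathbf S}\Psi_\alpha\big]_{\alpha_{r,s}}=\Big(\operatorname*{Res}_{\sigma_0}\mathcal C_{\omega_*}\Big)\Psi_{Q-y}.\tag{5.6}$$

**Step 3: the DOZZ residue.** From (2.8) and $l(z+1)=-z^2l(z)$ we get $\Upsilon(z)\Upsilon(z+Q)=-z^2\,\Upsilon(z+b)\Upsilon(z+1/b)$. Multiplying these identities over an $r\times s$ rectangle gives
$$\frac{\Upsilon(z)\Upsilon(z+\sigma_0)}{\Upsilon(z+rb)\Upsilon(z+s/b)}=(-1)^{rs}\varpi(z)^2.\tag{5.7}$$
At $\sigma=\sigma_0$ we have $\alpha_2=Q-\sigma_0-a$. So the last fraction in (4.1), for $\omega=\omega_*$, is (5.7) at $z=a$. Letting $z\to-\sigma_0$ in (5.7) gives
$$\frac{\Upsilon'(-\sigma_0)\Upsilon'(0)}{\Upsilon'(-rb)\Upsilon'(-s/b)}=(-1)^{rs}\varpi(-\sigma_0)^2 .$$
The pole of $\mathcal C_{\omega_*}$ comes from the simple zero of $\Upsilon(\omega_*-\sigma)$, and $\{\omega_*,\sigma_0-\omega_*\}=\{rb,s/b\}$. By (5.1),
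$$\operatorname*{Res}_{\sigma_0}\mathcal C_{\omega_*}=-p^2\,\kappa^{(\sigma_0-y)/2b}\,\frac{\Upsilon(-y)}{\Upsilon'(-\sigma_0)}.$$
Insert this in (5.6). By (2.9), we may replace $y$ by $x_{-r,s}=\pm y$. This yields
$$\partial_\alpha\big[\mathbf S\tilde{\mathbf S}\Psi_\alpha\big]_{\alpha_{r,s}}=-\Theta^2\kappa^r\,\frac{\Upsilon(-\sigma_0+2rb)}{\Upsilon'(-\sigma_0)}\;\Psi_{\alpha_{-r,s}}.\tag{5.8}$$

**Step 4: the constant.** Apply the shift by $b$ in (2.8) $2r$ times, and use $l(-s+\epsilon)\sim(-1)^s/(s!^2\epsilon)$. This gives
$$\frac{\Upsilon(-\sigma_0+2rb)}{\Upsilon'(-\sigma_0)}=\frac{(-1)^s\,b^{2r(1+2s+b^2)}}{b\,s!^2}\;l(-s-rb^2)\prod_{j=1}^{r-1}l(-s+jb^2)\,l(-s-jb^2).$$
The functional equation of $l$ gives
$$l(-s+u)\,l(-s-u)=-\prod_{|k|\le s}(u+k)^{-2},\qquad l(-s-u)=l(s-u)\prod_{k=1-s}^s(u+k)^{-2}.$$
Hence the ratio equals $(-1)^{r+s-1}b^{1-2s+2rb^2}\,l(s-rb^2)\,\Xi^{-2}$, where
$$\Xi=\prod_{k=1}^sx_{0,k}\ \prod_{j=1}^{r-1}\prod_{|k|\le s}x_{j,k}\ \prod_{k=1-s}^sx_{r,k}.$$

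By the definition of $R_{r,s}$,
$$\Theta=\Pi\,\Pi',\qquad \Pi'=\prod_{|k|<s}x_{r,k}\prod_{j=1-r}^rx_{j,s}.$$
The factors of $\Pi$ form $2rs-r-s$ pairs $\pm x_{j,k}$. Up to sign, $\Xi$ is the product of $\Pi'$ and one factor from each pair. So $\Theta^2=(-1)^{r+s}\,\Pi\,\Xi^2$. The constant in (5.8) is therefore $B_{r,s}$, which proves (1.1).

Next, since $x\Gamma(x/b)=b\,\Gamma(1+x/b)$,
$$\frac{\mathcal N(x_{r,s})}{\mathcal N(x_{-r,s})}B_{r,s}=b^{1+2r-2s}\,\Pi\,\frac{\Gamma(s+rb^2)}{\Gamma(1-s+rb^2)}\,\frac{\Gamma(1+r+s/b^2)}{\Gamma(1-r+s/b^2)}=\Pi\,\Pi'=\Theta .$$
Together with (5.5) and $\partial_\alpha\Delta_\alpha|_{\alpha_{r,s}}=\sigma_0/2$, this turns (1.1) into (1.2).

**Step 5: all $\gamma$.** Pair the identities with a test function and approximate $b$ by transcendental numbers. The quantities $h_{r,s}$, $S_{r,s}$ and $R_{r,s}$ are continuous in $b$. By Proposition 3.1(b) and Cauchy's formula, both the vanishing of the singular vectors and (1.2) pass to the limit.

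The function $1/\mathcal N(x)$ is entire in $x$ and jointly continuous in $(b,x)$. So (1.1) also passes to the limit whenever $l(s-rb^2)$ is finite. ∎

## 6. Proof of Theorem B

**The residues.** Let $b^2\notin\mathbb Q$. Write $S=S_{r,s}$, $\epsilon=h-h_{r,s}$ and $h'=h_{r,s}+rs$. We first note that for all $u,u'\in\mathfrak U$,
$$\epsilon^{-1}\,\mathbf u\tilde{\mathbf u}'\,\mathbf S\tilde{\mathbf S}K(h)\longrightarrow R_{r,s}\,\mathbf u\tilde{\mathbf u}'K(h')\quad\text{in }\mathcal D_\beta\text{ as }\epsilon\to0.\tag{6.1}$$
For $u=u'=1$ this is Theorem A. Applying one more mode gives convergence in $\mathcal D'_\beta$, by (2.1). The left side is meromorphic with values in $\mathcal D_\beta$, so it converges there too. Induction proves (6.1).

In the definition of $\mathsf P_{N,\tilde N}$, split both inverse matrices into polar and regular parts, using Lemma 2.1. A term with exactly one polar part is regular, because $\mathbf SK$ and $\tilde{\mathbf S}K$ vanish at $h_{r,s}$. The term with two polar parts is present only if $rs\le\min(N,\tilde N)$. By (6.1), it has at most a simple pole, with residue (1.4).

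**Part 1.** Equation (1.3) defines meromorphic functions $\mathsf Z_{N,\tilde N}$ recursively, with $\mathsf Z_{0,0}=K$.

For $b^2\notin\mathbb Q$, we show by induction on $n=\min(N,\tilde N)$ that they are entire. By the induction hypothesis, $\mathsf Z_{N,\tilde N}$ has at most simple poles, located at the $h_{r,s}$ with $rs\le n$. By (1.4) and Lemma 2.1, the residue at $h_{r,s}$ is
$$R_{r,s}^{-1}\Big[\mathsf P_{N-rs,\tilde N-rs}(h')-\sum_{m=rs}^n\mathsf Z_{N-m,\tilde N-m}(h'+m-rs)\,\mathsf G_{m-rs}(h')\Big](S\otimes S).$$
The bracket vanishes, by (1.3) at levels $(N-rs,\tilde N-rs)$.

Now let $b$ and $h_0\in\mathbb C$ be arbitrary. The function $\mathsf Z_{N,\tilde N}$ is built from finitely many descendants of the states $K(h+j)$ and entries of the matrices $F^{-1}_{h+j}$. Choose a small circle around $h_0$ such that these entries have no pole on or inside it, except possibly at $h_0$.

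By Proposition 3.1(b), the integrals
$$\oint(h-h_0)^k\langle\mathsf Z_{N,\tilde N}(h),f\rangle\,dh,\qquad k\ge0,$$
are continuous in the parameter near $b$. They vanish when the square of the parameter is irrational, so they vanish at $b$. Thus $\mathsf Z_{N,\tilde N}$ is regular at $h_0$.

**Part 2.** Off the Kac table the $q_{\alpha,\nu,\tilde\nu}$ form a basis, so $\mathcal P_\alpha$ is holomorphic there.

For $\chi\in\mathcal F_{N,\tilde N}$, define a linear form on $\mathfrak U_N\otimes\mathfrak U_{\tilde N}$ by
$$\ell_{\alpha,\chi}(L_{-\nu}\otimes L_{-\tilde\nu})=\langle\chi,q_{2Q-\bar\alpha,\nu,\tilde\nu}\rangle_{L^2(\mathbb P)}.$$
Testing on $\chi=q_{\alpha,\nu,\tilde\nu}$ and using (2.4) gives
$$\mathcal N(Q-\alpha)\,\mathcal P_\alpha\chi=(\mathrm{id}\otimes\ell_{\alpha,\chi})\,\mathsf P_{N,\tilde N}(\Delta_\alpha).\tag{6.2}$$
Suppose $\operatorname{Re}\alpha<Q$. Then $2Q-\bar\alpha$ is not in the Kac table, so $\chi\mapsto\ell_{\alpha,\chi}$ is an isomorphism, depending holomorphically on $\alpha$. Also $\mathcal N(Q-\alpha)$ is finite and nonzero, and $\partial_\alpha\Delta_\alpha\neq0$. So the order of the pole of $\mathcal P_\alpha|_{\mathcal F_{N,\tilde N}}$ at $\alpha_0$ equals that of $\mathsf P_{N,\tilde N}$ at $\Delta_{\alpha_0}$.

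Call this order $o_{N,\tilde N}$, and let $e_m$ be the order of the pole of $\mathsf G_m$ at the same point. Since $L_1$ and $L_{-1}$ are adjoint for $F_h$,
$$(L_1\otimes1)\mathsf G_{m+1}=(1\otimes L_{-1})\mathsf G_m,\qquad(\mathbf L_1\otimes1\otimes1)\mathsf P_{N+1,\tilde N}=(1\otimes L_{-1}\otimes1)\mathsf P_{N,\tilde N}.$$
The analogous identity holds for $\tilde N$. Left multiplication by $L_{-1}$ is injective on $\mathfrak U$, while $L_1$ and $\mathbf L_1$ cannot increase the order of a pole. Hence $e_m$ and $o_{N,\tilde N}$ are nondecreasing in each index.

Let $n=\min(N,\tilde N)$. Part 1 gives $o_{N,\tilde N}\le e_n$. If $e_n>0$, let $m\le n$ be minimal with $e_m=e_n$. By (1.3),
$$\mathsf P_{m,m}(h)=K(h+m)\otimes\mathsf G_m(h)+(\text{terms with poles of order}<e_n).$$
Since $K$ never vanishes, $o_{m,m}=e_n$. By monotonicity, $o_{N,\tilde N}=e_n$. The Kac determinant shows that $e_n>0$ exactly when $\alpha_0=\alpha_{r,s}$ for some $rs\le n$.

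**Part 3.** This follows from Part 2, Lemma 2.1 and the residue computation above. ∎

Finally, we recover the irreducibility theorem of [BW1]. For $u\in\mathfrak U_N$ we have $\mathbf uK(h)=(\mathrm{id}\otimes F_h(u,\cdot))\,\mathsf P_{N,0}(h)$, and $\mathsf P_{N,0}$ is entire. So the radical of $F_h$ annihilates $K(h)$. As $K(h)\ne0$, it generates the irreducible highest-weight module for every $h\in\mathbb C$.
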